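\documentclass[11pt,oneside,notitlepage]{book}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\bW}{\mathbb W}
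\newcommand{\fc}{\mathfrak c}
\newcommand{\fh}{\mathfrak h}
\newcommand{\bs}{\mathbf s}
\newcommand{\sH}{\mathsf H}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Frob}{\mathrm{Frob}}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\newenvironment{abstract}
{\begin{center}\small\bfseries Abstract\end{center}\begin{quote}\small}{\end{quote}}

\title{\textbf{The higher arithmetic fundamental lemma for the orthogonal Gan--Gross--Prasad model}}
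\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\frontmatter
\maketitle

\begin{abstract}
We formulate and prove a higher arithmetic fundamental lemma for orthogonal groups over local function fields of odd characteristic. In every rank and for every $r\ge0$, the $r$-th central derivative of the metaplectic orbital integral of Mao and Wan is the intersection number of two Gross--Prasad cycles on a moduli space of local shtukas with $r$ legs. We deduce this from an isomorphism of cohomology groups which refines the fundamental lemma.
\end{abstract}

{\let\clearpage\relax\tableofcontents}

\mainmatter

\chapter{Introduction}

\section{The arithmetic Gan--Gross--Prasad conjecture}

Consider quadratic spaces $W\subset V$ of codimension one over a global field, and a tempered cuspidal representation $\pi\boxtimes\pi'$ of $\SO(V)\times\SO(W)$. The conjecture of Gross and Prasad \cite{GP} relates its period along the diagonal $\SO(W)$ to $L(\frac12,\pi\times\pi')$. The arithmetic version \cite[\S27]{GGP} relates the height of the diagonal cycle on a product of Shimura varieties to $L'(\frac12,\pi\times\pi')$; for $\dim V=3$ it is the Gross--Zagier formula. Over function fields one has moduli spaces of shtukas with any number $r$ of legs. Yun and Zhang \cite{YZ} discovered, for $\mathrm{PGL}_2=\SO(3)$, that the self-intersection of the cycle then computes the $r$-th central derivative.

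In the relative trace formula approach, each of these formulas rests on a local identity at the unramified places. This is the fundamental lemma for $r=0$, the arithmetic fundamental lemma for $r=1$, and the \emph{higher arithmetic fundamental lemma} for general $r$.

\subsection*{The unitary case}

For unitary groups the relevant orbital integrals are those of Jacquet and Rallis.
\begin{itemize}
\item Yun \cite{Yun} proved the fundamental lemma in large positive characteristic, using the smallness of two Hitchin-type fibrations.
\item W.~Zhang formulated the arithmetic fundamental lemma \cite{Z12} and proved it over $\mathbb Q_p$ for large $p$ \cite{Z21}. Mihatsch and Zhang \cite{MZ} extended the proof to other $p$-adic fields.
\item Yun \cite[\S3.5]{YunICM} stated the higher arithmetic fundamental lemma for unitary shtukas and sketched a strategy of proof.
\item For the split form $\GL_n\times\GL_{n-1}$, global higher derivative formulas were obtained by categorical methods by S.~Liu and Z.~Wang \cite{LW,Wang}.
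\end{itemize}

\subsection*{The orthogonal case}

Li and Zhu \cite{LZ} posed the local intersection problem for $r=1$ on GSpin Rapoport--Zink spaces and solved it for minuscule elements; see also \cite{HLZ}. At that time there was no orbital integral with which to compare the answer. Mao and Wan \cite{MW} have now constructed a relative trace formula comparison for $\SO(2n+1)\times\SO(2n)$ and proved its fundamental lemma over $p$-adic fields with odd residue cardinality $q>3$. Their orbital integrals are signed and weighted lattice counts, with weights coming from an exceptional representation of the double cover of $\GL_{2n}$. They depend on a complex variable, and the theorem of \cite{MW} evaluates them at the centre. We know of no published interpretation of their derivatives in general rank.

\section{The intersection numbers}

We interpret the whole Taylor series of these orbital integrals over $F=\mathbb F_q((t))$, for every odd $q$.

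\subsection*{The setting}

Let $V=W\oplus Fe$ be a quadratic space over $F$ with $(e,e)=1$. The Rapoport--Zink space $\cN^r_W$ classifies chains $L_0,\dots,L_r$ of selfdual lattices in $W$ in which consecutive terms differ by a minuscule modification and $L_r$ is the Frobenius pullback of $L_0$. The graph $\Delta$ of $L\mapsto L\oplus\cO e$ is a cycle of middle dimension in the product of $\cN^r_W$ and $\cN^r_V$ over the space of legs. Call $g\in\SO(V)$ \emph{regular} if $e$ is a cyclic vector for $g$. Then $\Delta\cap g\Delta$ is a projective scheme, possibly of positive dimension, and we put
\[\Int_r(g)=\chi\bigl(\cO_\Delta\otimes^{\mathbb L}\cO_{g\Delta}\bigr).\]
For $\dim V=2n+1$, let $z$ be the linear datum matching $g$, and let $J(z,s)$ be the Mao--Wan orbital integral of the unit element, normalized so that its centre is $s=0$. For $\dim V=2n$ we define $z$ and $J(z,s)$ by a variant of the same formulas. The precise definitions are in Chapter~\ref{ch:comparison}.

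\subsection*{Main results}

\noindent\textbf{Theorem} (Theorem~\ref{thm:main})\textbf{.} \emph{Let $q$ be odd and $\dim V\ge2$. For every regular $g\in\SO(V)$ and every $r\ge0$,}
\[\Int_r(g)=\frac1{(-\log q)^r}\,\frac{d^r}{ds^r}\Big|_{s=0}J(z,s).\]

The case $r=0$ is the Mao--Wan fundamental lemma in positive characteristic, including $q=3$; our proof does not use their theorem. The case $r=1$ is the arithmetic fundamental lemma for orthogonal groups in equal characteristic. No condition relates the characteristic to the rank.

The theorem is a consequence of a statement about cohomology (Theorem~\ref{thm:coh}). A Hecke operator acts semisimply on the cohomology of the orthogonal lattice scheme, with eigenvalues among $N,N-2,\dots,-N$ for an explicit $N$. The eigenspace for $N-2d$ is isomorphic, as a graded Frobenius module, to the cohomology of the $d$-th linear lattice scheme with coefficients in a metaplectic complex.

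\section{Outline of the proof}

We follow the strategy of \cite{Yun,YZ,YunICM}: place both sides in families, prove that the direct images have full support, compare them generically, and apply a Lefschetz formula. Three further steps are needed.

First, the metaplectic weight must become a sheaf, with its exact sign. We express the weight through determinant lines (Proposition~\ref{prop:weight}) and realize it as the cohomology of a Kummer sheaf on a Grassmannian (Proposition~\ref{prop:stalk}). Sheaves of this kind are familiar from the generalized Springer correspondence \cite{Lusztig} and the twisted Satake equivalence \cite{FL}. The Grassmannian model gives selfduality and Frobenius traces directly.

Second, this complex has stalks in positive degrees, so smallness of the linear family would not be enough. We bound fibre dimensions and stalk degrees together, by computing the second moment of the lattice counts (Proposition~\ref{prop:jets}). The underlying count of pairs of lattices is the one behind the monopole formula of \cite{BFN}.

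Third, we must transport the intersection number from the Rapoport--Zink space to the family. Following Siebert's formula for virtual classes \cite{Siebert}, we express it through Fulton's canonical class. It then depends only on a finite algebra with involution, and no global shtukas are needed.

Chapter~\ref{ch:factors} reduces the theorem to a Lie algebra identity by a residual decomposition, modelled on \cite[Chapter 4]{MW}. Chapter~\ref{ch:FL} proves that identity assuming the smallness theorem, whose proof occupies Chapter~\ref{ch:small}. The two propositions about the weight are proved in Appendix~\ref{app}.

\section{What remains to be done}

Our theorem is local, and it concerns the unit element of the Hecke algebra in equal characteristic. We do not prove a global higher Gross--Zagier formula. To deduce one from a comparison of trace formulas, one still needs
\begin{enumerate}[label=(\arabic*)]
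\item the same identity for enough Hecke operators to separate the spectrum;
\item the contributions of the singular orbits and of the ramified places;
\item the spectral expansions of both sides.
\end{enumerate}

\chapter{Notation and background}

\section{Fields, lattices and even modules}\label{sec:notation}

Let $k=\mathbb F_q$ with $q$ odd, $\cO=k[[t]]$ and $F=k((t))$. We write $\eta$ for the quadratic character of $k^\times$ and $(a,b)$ for the Hilbert symbol of $F$. Cohomology is geometric, with coefficients in $\Ql$, and $\Frob$ is the geometric Frobenius.

Let $f\in\cO[x]$ be monic and $\cA=\cO[x]/(f)$. Let $\res:\cA\to\cO$ be the coefficient of $x^{\deg f-1}$. The pairing $\res(aa')$ is perfect, and $\sum_{i\ge0}\res(\varphi x^i)x^{-i-1}=\varphi/f$ when $\deg\varphi<\deg f$. This proves the following.

\begin{lemma}\label{lem:dual}
Let $\lambda$ be a linear form on $\cA\otimes F$ with $\sum_i\lambda(x^i)x^{-i-1}=\varphi/f$, where $\varphi\in\cO[x]$ is prime to $f$ in $F[x]$. The dual of $\cA$ for the pairing $\lambda(aa')$ is $\varphi^{-1}\cA$.
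\end{lemma}

A $k[t]$-module $T$ of finite length is \emph{even} if all Jordan blocks of $t$ on $T\otimes\bar k$ have even size. To an eigenvalue with blocks $2\mu_1\ge2\mu_2\ge\cdots$ we attach the number $\sum_i(i-1)\mu_i$, and $\nu(T)$ is the sum of these numbers. For an even $\cO$-module $T=\bigoplus_i(\cO/t^{2\mu_i})e_i$ put
\[o(T)=\bigwedge_i\bigl(e_i\wedge te_i\wedge\dots\wedge t^{2\mu_i-1}e_i\bigr)\in\det\nolimits_kT .\]
This is well defined modulo $k^{\times2}$. Indeed, the reductive quotient of $\Aut(T)$ is a product of general linear groups indexed by the block sizes $j$. The determinant of an automorphism with components $g_j$ is $\prod_j(\det g_j)^j$, which is a square.

Let $C$ be an automorphism of an $F$-vector space with $\val\det C$ even, and let $\Lambda_0\subset\Lambda$ be lattices with $C\Lambda_0\subset\Lambda_0$ and $C\Lambda\subset\Lambda$. Define $\iota:\det(\Lambda_0/C\Lambda_0)\to\det(\Lambda/C\Lambda)$ by
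\begin{equation}\label{eq:iota}
\iota(\theta)\wedge C\zeta=\zeta\wedge\theta\quad\text{in }\det(\Lambda/C\Lambda_0),
\end{equation}
where $\zeta$ is any basis of $\det(\Lambda/\Lambda_0)$. For a fixed $\Lambda_0$ with $\Lambda_0/C\Lambda_0$ cyclic over $\cO$, put
\[\omega_C(\Lambda)=\eta\Bigl(\frac{\iota\,o(\Lambda_0/C\Lambda_0)}{o(\Lambda/C\Lambda)}\Bigr)\,q^{\nu(\Lambda/C\Lambda)}\]
if $\Lambda/C\Lambda$ is even. Put $\omega_C(\Lambda)=0$ otherwise, and in particular when $\val\det C$ is odd. Two rules follow at once from \eqref{eq:iota}.
\begin{enumerate}[label=(R\arabic*)]
\item\label{R1} If $C'$ commutes with $C$ and is an automorphism of both $\Lambda_0$ and $\Lambda$, then $\omega_{CC'}(\Lambda)=\omega_C(\Lambda)\,\eta(\det(C'\mid\Lambda/\Lambda_0))$.
\item\label{R2} If $(C,\Lambda_0,\Lambda)=(C',\Lambda_0',\Lambda')\oplus(C'',\Lambda_0'',\Lambda'')$ and $\det C''$ is a unit, then $\omega_C(\Lambda)=\omega_{C'}(\Lambda')\,\eta(\det(C''\mid\Lambda''/\Lambda''_0))$.
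\end{enumerate}

\section{The metaplectic cover}

We use the conventions of \cite[Chapter 2]{MW}. That paper works in characteristic zero, but the statements we quote from it are matrix and cocycle computations which are valid over $F$.

Let $\widetilde\GL_n(F)$ be the double cover with Banks--Levy--Sepanski cocycle $\sigma$, section $\bs$, and splitting $\kappa$ over $\GL_n(\cO)$. Put $C^h=h^{-1}Ch$ and
\[\epsilon(C,h)=\sigma(C,h)\,\sigma(h,C^h)\,(\det C,\det h).\]
Let $\cB$ be the normalized spherical Shalika function of the exceptional representation (\cite[Lemma 4.2]{KM}, \cite[Lemma B.1.2]{MW}). It is the genuine $\kappa(\GL_n(\cO))$-biinvariant function that is supported over the integral matrices with even cokernel and satisfies
\[\cB\bigl(\bs(\diag(t^{2\mu_1},\dots,t^{2\mu_n}))\bigr)=q^{\sum(i-1)\mu_i}\qquad(\mu_1\ge\dots\ge\mu_n\ge0).\]
Put $\cW(C)=\cB(\bs(C))$. The next statement is proved in \S\ref{sec:cover}.

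\begin{proposition}\label{prop:weight}
Suppose that $C^{h_0}$ is integral and upper Hessenberg with subdiagonal entries $1$, and let $\Lambda_0=h_0\cO^n$. For every $C$-stable lattice $\Lambda=h\cO^n\supset\Lambda_0$,
\[\epsilon(C,h_0)\,\epsilon(C,h)\,\cW(C^h)=\omega_C(\Lambda).\]
\end{proposition}

\section{Intersection theory}

Let $Z$ be a closed subscheme of a smooth scheme $X$. Fulton's class $c_F(Z)=c(T_X)\cap s(Z,X)$ depends only on $Z$, and it is multiplicative for products \cite[Examples 4.2.5, 4.2.6]{Fulton}. Suppose that $Z$ is projective and is the preimage, under a morphism $X\to X'$, of a regularly embedded $Y\subset X'$ of codimension $\dim X$ with normal bundle $N_Y$. Then
\begin{equation}\label{eq:fulton}
\chi\bigl(\cO_X\otimes^{\mathbb L}_{\cO_{X'}}\cO_Y\bigr)=\deg(Y\cdot X)=\int_Zc(N_Y-T_X)\cap c_F(Z).
\end{equation}
This is a statement about the normal cone $C_ZX\subset N_Y|_Z$. Filtering the Koszul complexes by powers of the ideal of $Z$ replaces $X$ and $Y$ by this cone and the zero section. Riemann--Roch then identifies the first term with $\int c(N_Y)\cap s(Z,X)$; see \cite[Proposition 6.1, \S18.3]{Fulton}.

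Hence \eqref{eq:fulton} also holds when $X$ and $X'$ are formally smooth noetherian formal schemes over $k$ and $Z$ is a projective scheme. The proof that $c(T_X)\cap s(Z,X)=c_F(Z)$ is unchanged: embed $Z$ in the product of $X$ and a projective space, and use the exact sequences of cones given by the two projections.

We use the Lefschetz formula of \cite[\S A.4, Proposition A.12]{YZ} in the following form. Let $M$ be a smooth separated $k$-scheme of pure dimension $d$, and let $f:M\to U$ be proper. A $d$-cycle $\xi$ on $M\times_UM$ induces an endomorphism $\xi_*$ of $Rf_*\Ql$, compatibly with composition of correspondences. For $a\in U(k)$, the part over $a$ of the intersection of $\xi$ with the graph of Frobenius has degree
\begin{equation}\label{eq:lefschetz}
\Tr\bigl(\xi_*\circ\Frob\mid H^*(M_a)\bigr).
\end{equation}

\chapter{The local comparison}\label{ch:comparison}

\section{Matching and orbital integrals}

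Let $z=(A,b,c)$ consist of a matrix $A\in\Mat_n(F)$, a column $b$ and a row $c$. Put
\[B=A+bc-1\quad\text{if }\dim V=2n+1,\qquad B=A-1\quad\text{if }\dim V=2n .\]
Let $C_b$ have columns $A^ib$ and let $R_c$ have rows $cA^i$, for $0\le i<n$. We call $z$ \emph{regular} if $A$, $B$, $C_b$ and $R_c$ are invertible. Define polynomials in $y$ by
\[P_A(y)=\det(y-A),\qquad P_B(y)=\det(y-1-B),\qquad c(y-A)^{-1}b=\rho(y)/P_A(y).\]
Then $P_B=P_A-\rho$ if $\dim V$ is odd, and $P_B=P_A$ if $\dim V$ is even. In both cases
\begin{equation}\label{eq:rhoB}
c(y-1-B)^{-1}b=\rho(y)/P_B(y).
\end{equation}

\paragraph{Odd dimension.} Let $\beta$ be the symmetric form on $F^n$ with $\beta(A^ib,A^jb)=cA^{i+j}b$. Give $W=F^n\oplus F^n$ the form $\beta(A\,\cdot,\cdot)\oplus-\beta(B\,\cdot,\cdot)$, and define $g$ on $V=W\oplus Fe$ by
\[g(v_1,v_2,\alpha)=(-v_1+2v,\ v_2-2v,\ \alpha-2cv),\qquad v=Av_1-Bv_2+\alpha b .\]
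By \cite[Proposition 3.2.2]{MW}, this is a bijection from the $\GL_n(F)$-orbits of regular $z$ to the isometry classes of pairs $(W,g)$ with $\dim W=2n$ and $g\in\SO(V)$ regular. We say that $z$ \emph{matches} $g$.

\begin{lemma}\label{lem:resolvent}
Let $\dim V=2n+1$ and $y=(x+1)^2/4x$. Then
\[\det(x-g)=(x-1)(4x)^nP_A(y),\qquad\bigl((x-g)^{-1}e,e\bigr)=\frac{(x-1)P_A(y)+(x+1)P_B(y)}{2x(x-1)P_A(y)}.\]
\end{lemma}
\begin{proof}
The first formula is \cite[Lemma 4.2.2]{MW}. The equation $(x-g)(v_1,v_2,\alpha)=e$ says that $(x+1)v_1=2v$, $(x-1)v_2=-2v$ and $(x-1)\alpha=1-2cv$. Substituting in the definition of $v$ gives $((x+1)^2-4xA)v=(x+1)b$. Hence $(x-1)\alpha=1-\frac{x+1}{2x}\rho(y)/P_A(y)$, which is the second formula.
\end{proof}

\paragraph{Even dimension.} Let $\dim V=2n$ and let $g$ be regular. Its generalized eigenspaces for $\pm1$ have even dimension, because $\det g=1$. If one of them were nonzero, a Cayley transform of $g$ would be a skewadjoint operator on it with a one dimensional kernel, which is impossible. So $g\pm1$ are invertible. Put $A=(g+2+g^{-1})/4$ and $u_0=g-g^{-1}$. Then $u_0^2=16A(A-1)$ is invertible, and $V$ is the orthogonal sum of $E=F[A]e$ and $u_0E$. Thus $z=(A|_E,\,e,\,(\cdot,e))$ is a regular triple of size $n$. We say that it matches $g$.

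\begin{definition}
For regular $z$ put
\begin{multline*}
J(z,s)=\Bigl|\frac{\det R_c}{\det C_b}\Bigr|^s\epsilon(A,C_b)\epsilon(B,C_b)\\
\times\int_{\GL_n(F)}\epsilon(A,h)\epsilon(B,h)\cW(A^h)\cW(B^h)\,\mathbf 1(h^{-1}b)\,\mathbf 1(ch)\,|\det h|^{2s}\,dh .
\end{multline*}
Here $\mathbf 1$ is the indicator function of integral vectors, and $\GL_n(\cO)$ has volume one.
\end{definition}

For $\dim V$ odd, this is the local orbital integral \cite[(3.1.6)]{MW} of the basic data at the point $\frac12+s$, normalized as in \cite[Lemma 3.2.7]{MW}. We have added the first factor, whose product over the places of a global field is $1$.

\section{Local shtukas and the fundamental lemma}\label{sec:RZ}

For a $k$-algebra $R$, a \emph{lattice} in $V\otimes_FR((t))$ is a finite projective $R[[t]]$-submodule that spans it. A selfdual lattice $L'$ is \emph{adjacent} to a selfdual lattice $L$ if $L+L'$ is a lattice and $\cL=(L+L')/L$ is an invertible $R$-module. Then $t$ acts on $\cL$ by a nilpotent $\tau\in R$, called the \emph{leg}. Multiplication by $t-\tau$ identifies $\cL$ with an isotropic line in $L/(t-\tau)L$.

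For fixed $L$, the map $L'\mapsto(\tau,\cL)$ is a bijection onto the set of pairs of a nilpotent and an isotropic line. To invert it, choose locally a hyperbolic pair $e_+,e_-$ in $L$ with $e_+$ spanning $\cL$. Then replace $e_\pm$ by $(t-\tau)^{\mp1}e_\pm$ and keep their orthogonal complement.

\begin{definition}
$\cN^r_V(R)$ is the set of chains $L_0,\dots,L_r$ of selfdual lattices such that $L_{i-1}$ is adjacent to $L_i$ and $L_r=\Fr_R^*L_0$. Here $\Fr_R$ is the $q$-th power map of $R$. Put $\cL_i=(L_{i-1}+L_i)/L_i$. The legs give a map $\cN_V^r\to\mathbb D^r=\Spf k[[\tau_1,\dots,\tau_r]]$.
\end{definition}

This is the basic Rapoport--Zink space of local shtukas with $r$ minuscule legs. It is a union of closed subschemes of finite type. Its completion along such a subscheme $Z$ is a noetherian formal scheme, by the usual argument (compare \cite[\S2]{LH}). Namely, suppose that an $R$-point lies in $Z$ modulo an ideal killed by $\Fr^j$. Then $\Fr^{j*}L_0$ and the $\tau_i^{q^j}$ come from a point of $Z$. Since $L_0$ is joined to $\Fr^{j*}L_0$ by $rj$ adjacencies, all the $L_i$ are bounded in terms of $Z$ and $j$. So these points form a scheme of finite type, and the completion is the union of these Frobenius neighbourhoods.

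Under a square zero extension, the lift of $L_r=\Fr^*L_0$ is predetermined. One then lifts $(\tau_i,\cL_i)$ freely for $i=r,\dots,1$. Hence $\cN^r_V$ is formally smooth over $\mathbb D^r$, and in $K$-theory
\begin{equation}\label{eq:tangent}
T_{\cN_V^r/\mathbb D^r}=\sum_{i=1}^r\Hom(\cL_i,\cL_i^\perp/\cL_i),
\end{equation}
of rank $r(\dim V-2)$.

Let $\Delta\subset\cN^r_W\times_{\mathbb D^r}\cN^r_V$ be the graph of $L\mapsto L\oplus R[[t]]e$, and let $g$ act on the second factor. For regular $g$, we shall see that $\Delta\cap g\Delta$ is a projective scheme. Put $\Int_r(g)=\chi(\cO_\Delta\otimes^{\mathbb L}\cO_{g\Delta})$, computed on the completion along it, with dimensions taken over $k$.

\begin{theorem}[Higher arithmetic fundamental lemma]\label{thm:main}
Let $q$ be odd and $\dim V\ge2$. Let $g\in\SO(V)$ be regular and let $z$ match $g$. Then
\[J(z,s)=I(g,s):=\sum_{r\ge0}\Int_r(g)\,\frac{(-s\log q)^r}{r!}.\]
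\end{theorem}

Chapters \ref{ch:factors}--\ref{ch:small} are devoted to the proof.

\chapter{The two Lie factors}\label{ch:factors}

\section{The Lie model and the residual decomposition}

A \emph{quadratic algebra} is a finite commutative $k$-algebra $Q$ with an involution $f\mapsto\bar f$, for which there is an invariant linear form $\lambda$ with $\lambda(f\bar f')$ nondegenerate. An ideal $I\subset Q\otimes R$ is \emph{Lagrangian} if it is a subbundle of half the rank and $I\bar I=0$. Equivalently, $I$ is a Lagrangian subbundle for $\lambda(f\bar f')$. These ideals form a projective scheme $\cM(Q)$.

Call $I'$ adjacent to $I$ if $I+I'$ is a subbundle and $(I+I')/I$ is invertible. This is a closed condition, since the parity of $\dim(I+I')/I$ is locally constant. Let $Z_r(Q)$ be the projective scheme of chains $I_0,\dots,I_r=\Fr^*I_0$ of successively adjacent Lagrangian ideals. With $\cL_i=(I_{i-1}+I_i)/I_i$, put
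\[\Int_r(Q)=\int_{Z_r(Q)}\prod_{i=1}^rc(\cL_i^{-1})\cap c_F(Z_r(Q)),\qquad I(Q,s)=\sum_{r\ge0}\Int_r(Q)\frac{(-s\log q)^r}{r!}.\]

\begin{definition}[Lie model]
A \emph{Lie datum} is a pair $a=(P,\rho)$ in $\cO[S]$, with $P$ monic, $\deg\rho<\deg P$ and $P(0)\Res(P,\rho)\ne0$. Equivalently, it is a finite free $\cO$-algebra $\cA=\cO[S]/(P)$ with a generator $S$ and an element $\rho$, neither of which is a zero divisor. Put $N=\val\Res(P,\rho)$ and $\cA[u]=\cA\oplus\cA u$ with $u^2=S$ and $\bar u=-u$. Define
\[Q(a)=\cA[u]/(u\rho),\qquad J(a,s)=\sum_{\cA\subset\Lambda\subset\rho^{-1}\cA}\omega_S(\Lambda)\,q^{(2\dim_k(\Lambda/\cA)-N)s}.\]
The sum is over $\cA$-modules $\Lambda$, and $\omega_S$ is formed with $\Lambda_0=\cA$.
\end{definition}

Give $\cA[u]$ the symmetric form
\begin{equation}\label{eq:form}
(f_1+f_2u,\ f_1'+f_2'u)=\res\bigl(\rho\,(f_1f_1'-Sf_2f_2')\bigr).
\end{equation}
Then $u$ is skewadjoint and $\cA[u]^\#=(u\rho)^{-1}\cA[u]$. The residue at $t=0$ of this form makes $Q(a)\simeq\cA[u]^\#/\cA[u]$ a quadratic algebra, of dimension $2N+\val P(0)$. Its Lagrangian ideals correspond to the $u$-stable selfdual lattices containing $1$.

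Call $z$ \emph{integral} if $P_A$ and $\rho$ lie in $\cO[y]$. Equivalently, $P_A$ and all the $cA^ib$ are integral. In that case $\cO[A]=\cO[y]/(P_A)$ and $\cO[B]=\cO[y]/(P_B)$, where $y$ acts as $A$ and as $B+1$ respectively. An $\cO[y]$-module $X$ that is finite over $\cO$ splits as $X_1\oplus X_2$, with $y-1$ invertible on $X_1$ and topologically nilpotent on $X_2$. Define
\[a_1=\Bigl(\cO[A]_1,\ S=\frac y{y-1},\ \rho\Bigr),\qquad a_2=\Bigl(\cO[B]_2,\ S=\frac{y-1}y,\ \rho\Bigr).\]
In both cases $S-1$ is a unit, so its inverse is a polynomial in $S$, and therefore so is $y$. Hence $a_1$ and $a_2$ are Lie data.

\begin{theorem}[Factorization]\label{thm:factor}
If $z$ is not integral, then $J(z,s)=I(g,s)=0$. If $z$ is integral, then
\[I(g,s)=I(Q(a_1),s)\,I(Q(a_2),s),\qquad J(z,s)=J(a_1,s)\,J(a_2,s).\]
\end{theorem}

\section{The factorization of $I$}

A selfdual lattice containing $e$ has the form $L\oplus R[[t]]e$. So $\Delta\cap g\Delta$ classifies the chains in $\cN_V^r$ whose lattices contain $e$ and are stable under $g$. If it is nonempty, then $\det(x-g)$ and all the $(g^ie,e)$ are integral. This condition is equivalent to the integrality of $z$: use Lemma~\ref{lem:resolvent} in odd dimension, and the definition of $z$ in even dimension.

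Assume that $z$ is integral. Then $L_g=\cO[g]e$ is a lattice contained in $L_g^\#$. By Lemma~\ref{lem:dual}, $L_g^\#/L_g$ is free of rank one over a quotient $Q_g$ of $\cO[g]$. This is a quadratic algebra, with $\bar g=g^{-1}$.

\begin{lemma}
$\Delta\cap g\Delta\simeq Z_r(Q_g)$ and $\Int_r(g)=\Int_r(Q_g)$.
\end{lemma}
\begin{proof}
The lattices in question lie between the base changes of $L_g$ and $L_g^\#$, and they correspond to the Lagrangian ideals of $Q_g\otimes R$. This correspondence respects adjacency, Frobenius and the lines $\cL_i$. That proves the first claim.

Apply \eqref{eq:fulton} with $X=\Delta\simeq\cN^r_W$ and $Y=g\Delta$. The normal bundle of the graph $g\Delta$ is $T_{\cN^r_V/\mathbb D^r}$. On the intersection, the bundle $\cL_i^\perp/\cL_i$ for $V$ is the sum of the one for $W$ and the trivial line spanned by $e$. So \eqref{eq:tangent} gives $N_Y-T_X=\sum_i(\cL_i^{-1}-1)$.
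\end{proof}

\begin{lemma}
$Q_g\simeq Q(a_1)\times Q(a_2)$ as algebras with involution.
\end{lemma}
\begin{proof}
Suppose that $\dim V$ is odd. By Lemmas \ref{lem:dual} and \ref{lem:resolvent},
\[Q_g=\cO[y][x]\big/\bigl(x^2-(4y-2)x+1,\ (x-1)P_A,\ (x+1)P_B\bigr).\]
We have $4xy=(x+1)^2$ and $4x(y-1)=(x-1)^2$. On $(Q_g)_1$ the element $x-1$ is therefore a unit, and the last two relations become $P_A=0$ and $(x+1)\rho=0$. The substitution $u=(x+1)/(x-1)$ has $u^2=y/(y-1)$ and $\bar u=-u$, and it is invertible because $u^2-1$ is a unit. So $(Q_g)_1=Q(a_1)$. On $(Q_g)_2$ the element $x+1$ is a unit, and the relations become $P_B=0$ and $(x-1)\rho=0$. Here we use $u=(x-1)/(x+1)$.

Suppose that $\dim V$ is even. Then $\cO[g]=\cO[A]\oplus\cO[A]u_0$ is an orthogonal sum, and Lemma~\ref{lem:dual} gives $Q_g=\cO[g]/(u_0\rho)$. We use $u=u_0/(4y-4)$ on the first factor and $u=u_0/(4y)$ on the second.
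\end{proof}

It remains to see that $I(Q,s)$ is multiplicative. A Lagrangian ideal of $Q_1\times Q_2$ is a product of Lagrangian ideals. Locally on the base, each step of a chain changes exactly one factor. Hence $Z_r(Q_1\times Q_2)$ is the disjoint union, over $r_1+r_2=r$, of $\binom r{r_1}$ copies of $Z_{r_1}(Q_1)\times Z_{r_2}(Q_2)$, compatibly with the $\cL_i$. Since $c_F$ is multiplicative, $I(Q_1\times Q_2,s)=I(Q_1,s)I(Q_2,s)$.

\section{The factorization of $J$}

The integrand of $J(z,s)$ vanishes unless $\Lambda=h\cO^n$ is $A$-stable, contains $b$ and satisfies $c\Lambda\subset\cO$. This forces $z$ to be integral, which we now assume. The conditions then say that $\Lambda$ is an $A$-stable lattice between
\[\Lambda_0=C_b\cO^n=\cO[A]b=\cO[B]b\qquad\text{and}\qquad\Lambda_0^\vee=R_c^{-1}\cO^n .\]
By Lemma~\ref{lem:dual} and \eqref{eq:rhoB}, $\Lambda_0^\vee=\rho(A)^{-1}\Lambda_0=\rho(B+1)^{-1}\Lambda_0$. Since $bc$ maps $\Lambda_0^\vee$ into $\Lambda_0$, the operators $A$ and $B+1$ agree on $\Lambda_0^\vee/\Lambda_0$.

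Both $A^{C_b}$ and $B^{C_b}$ are integral Hessenberg matrices with subdiagonal entries $1$. So Proposition~\ref{prop:weight} gives
\begin{equation}\label{eq:Jsum}
J(z,s)=\sum_\Lambda\omega_A(\Lambda)\,\omega_B(\Lambda)\,q^{(2\dim(\Lambda/\Lambda_0)-\dim(\Lambda_0^\vee/\Lambda_0))s}.
\end{equation}

Write $\Lambda/\Lambda_0=X_1\oplus X_2$. Let $\Lambda'$ be the first component of $\Lambda$ as an $\cO[A]$-module, and $\Lambda''$ its second component as an $\cO[B]$-module. They are determined by $X_1$ and $X_2$ respectively. Hence $\Lambda\mapsto(\Lambda',\Lambda'')$ is a bijection onto the pairs of lattices occurring in $J(a_1,s)$ and $J(a_2,s)$. By \ref{R2},
\[\omega_A(\Lambda)=\omega_y(\Lambda')\,\eta(\det(y\mid X_2)),\qquad\omega_B(\Lambda)=\eta(\det(y-1\mid X_1))\,\omega_{y-1}(\Lambda'').\]
By \ref{R1}, the product is $\omega_{y/(y-1)}(\Lambda')\,\omega_{(y-1)/y}(\Lambda'')$. This completes the proof of Theorem~\ref{thm:factor}.\qed

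\begin{remark}[The minuscule case]
Suppose that $\det A\det B$ is a unit and $\Lambda_0^\vee/\Lambda_0=k[y]/(\prod h_i^{e_i})$, with distinct irreducible $h_i$ of degree $f_i$. Let $\eta_i=\pm1$ according as $y(y-1)$ is or is not a square modulo $h_i$. Then \eqref{eq:Jsum} reads
\[J(z,s)=\prod_i\sum_{j=0}^{e_i}\eta_i^j\,q^{(2j-e_i)f_is}.\]
By Theorem~\ref{thm:main}, $\Int_1(g)$ vanishes unless exactly one index $i_0$ has $\eta_{i_0}=-1$ and $e_{i_0}$ odd. In that case $\Int_1(g)=f_{i_0}(e_{i_0}+1)\prod_{\eta_i=1}(e_i+1)$. This is the equal characteristic analogue of the formula of \cite{LZ,HLZ}.
\end{remark}

\chapter{The fundamental lemma from smallness}\label{ch:FL}

By Theorem~\ref{thm:factor}, Theorem~\ref{thm:main} follows from the next statement.

\begin{theorem}\label{thm:Lie}
For every Lie datum $a_0$ we have $I(Q(a_0),s)=J(a_0,s)$.
\end{theorem}

Both sides equal $1$ if $P=1$, and both vanish if $\val P(0)$ is odd. From now on $n=\deg P\ge1$ and $\val P(0)=2m$. We call $(m,N)$ the \emph{type} of the datum, and put $N'=2m+N+1$.

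\begin{lemma}\label{lem:finite}
Let $a$ have type $(m,N)$. The algebra $Q(a)$, the lattices $\Lambda$, the modules $\Lambda/S\Lambda$ and the maps $\iota$ depend only on $a$ modulo $t^{N'}$.
\end{lemma}
\begin{proof}
The ideal $(P(u^2),u\rho(u^2))$ of $\cO[u]$ contains $t^{2m+N}$. By Nakayama's lemma it does not change when its generators change by multiples of $t^{N'}$. Identify $\cA$ with $\cO^n$ by the basis $S^i$. The matrices of $S$ and $\rho$ change by multiples of $t^{N'}$. So $\rho^{-1}\cA$ is unchanged, and the change in $S$ maps it into $t^{2m+1}\cA\subset tS\cA$. The remaining assertions follow.
\end{proof}

\section{The metaplectic complex}\label{sec:complex}

Let $\cT$ be a vector bundle of rank $2m$ on a scheme $X$, with an endomorphism $t$ and a basis $\theta$ of $\det\cT$. Let $\mathcal U$ be the tautological subbundle on $\pi:\Gr_m(\cT)\to X$. The formula
\[\Phi(v_1,\dots,v_m)=(v_1\wedge tv_1\wedge\dots\wedge v_m\wedge tv_m)/\theta\]
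defines a section $\Phi$ of $(\det\mathcal U)^{-2}$. Extracting its square root gives a double cover of $\Gr_m(\cT)$. Let $\cK$ be the anti-invariant part of the direct image of $\Ql$ from this cover. It is the Kummer sheaf with trace function $\eta(\Phi)$, extended by zero where $\Phi=0$. Put
\[\bW=R\pi_*\cK\,[m(m+1)]\bigl(\tfrac{m(m+1)}2\bigr).\]
The following is proved in \S\ref{sec:stalk}.

\begin{proposition}\label{prop:stalk}
Let $T$ be the fibre of $\cT$ at a geometric point. The stalk of $\bW$ there is zero unless $T$ is even, and in that case it is one dimensional and lies in degree $2\nu(T)$. If the point is $k$-rational and $T$ is an even $\cO$-module, then $\Frob$ acts on it by $\eta(\theta/o(T))\,q^{\nu(T)}$.
\end{proposition}

\begin{lemma}\label{lem:selfdual}
Suppose that $X$ is of pure dimension and that the morphism $X\to[\mathfrak{gl}_{2m}/\GL_{2m}]$ given by $(\cT,t)$ is smooth. Then $\bW[\dim X-m]$ is Verdier selfdual up to a Tate twist.
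\end{lemma}
\begin{proof}
The homomorphism $t:\mathcal U\to\cT/\mathcal U$ defines a morphism $\Gr_m(\cT)\to[\Mat_m/\GL_m\times\GL_m]$. It is smooth, because taking the lower left block of a matrix is surjective. Locally, $\Phi$ is a unit times the determinant of this homomorphism.

The Kummer sheaf of $\det$ on $\GL_m$ has the same $!$- and $*$-extensions to $\Mat_m$. Indeed, every singular matrix is fixed by a one parameter subgroup that scales $\det$ with weight one, and this forces the stalk of the $*$-extension to vanish. Hence $\cK[\dim X+m^2]$ is selfdual, and so is its direct image under the proper map $\pi$.
\end{proof}

\section{The two families}

By Lemma~\ref{lem:finite} we may assume that the coefficients of $a_0$ are polynomials in $t$. Let $\fc\simeq\mathbb A^{2n}$ be the space of pairs $(P,\rho)$. For a large integer $D$, let $\fc_D$ be the affine space of points of $\fc(k[t])$ of degree at most $D$.

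By Hensel's lemma, on an \'etale neighbourhood $U'$ of the rational point $a_0\in\fc_D$ there are factorizations
\[P(0)=p(t)\,p'(t),\qquad\Res(P,\rho)=h(t)\,h'(t).\]
Here $p$ and $h$ are monic and specialize at $a_0$ to $t^{2m}$ and $t^N$, and $p'h'$ is coprime to $ph$. Let $\cV\subset U'\times\mathbb A^1$ be the open set where $p'h'\ne0$. We form $\cA$ and $\cA[u]$ over $\cV$. Then $Q'=\cA/(\rho)$ and $Q=\cA[u]/(u\rho)$ are finite and locally free over $U'$, of ranks $N$ and $2N+2m$.

Let $\cM\to U'$ be the scheme of Lagrangian ideals of $Q$. Let $\cH_d\to U'$ be the scheme of $\cA$-modules $\cA\subset\Lambda\subset\rho^{-1}\cA$ for which $\Lambda/\cA$ is a subbundle of rank $d$ in $\rho^{-1}\cA/\cA$. Both are projective over $U'$.

On $\cH_d$ we have the bundle $\cT=\Lambda/S\Lambda$ of rank $2m$. We trivialize its determinant by $\theta=\iota(1\wedge t\wedge\dots\wedge t^{2m-1})$, using \eqref{eq:iota} and $\cA/S\cA=\cO_{U'}[t]/(p)$. So $\cH_d$ carries the complex $\bW$. By Proposition~\ref{prop:stalk} and the Grothendieck trace formula,
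\begin{equation}\label{eq:Jtrace}
J(a_0,s)=\sum_{d=0}^Nq^{(2d-N)s}\Tr\bigl(\Frob\mid H^*(\cH_{d,a_0},\bW)\bigr).
\end{equation}

Let $U\subset U'$ be the locus where $p=\alpha^2$ for a monic $\alpha$. Squaring is a closed immersion $\mathbb A^m\to\mathbb A^{2m}$ of spaces of monic polynomials. The map $a\mapsto p$ is smooth, since $P(0)$ is an arbitrary polynomial of degree at most $D$. Hence $U$ is smooth of codimension $m$ in $U'$, and we may assume it is connected. Let $U^\circ\subset U$ be the open set where $\alpha h$ has no multiple root.

\begin{theorem}[Smallness]\label{thm:small}
Let $D$ be sufficiently large. After shrinking $U'$ around $a_0$, the following hold.
\begin{enumerate}[label=(\arabic*)]
\item $\cM$ is smooth of pure dimension $\dim U$ and maps to $U$. Each $\cH_d$ has pure dimension $\dim U'$, and $\cH_d\to[\mathfrak{gl}_{2m}/\GL_{2m}]$ is smooth.
\item $U^\circ$ is dense in $U$.
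\item For $\delta\ge1$, each of the following conditions on $a$ defines a subset of $U$ of codimension greater than $2\delta$:
\begin{enumerate}[label=(\alph*)]
\item $\dim\cM_a\ge\delta$;
\item for some $d$ and some even $T$, the locus $\cT\simeq T$ in $\cH_{d,a}$ is nonempty of dimension at least $\delta-\nu(T)$.
\end{enumerate}
\end{enumerate}
\end{theorem}

We assume this theorem for the rest of the chapter.

\section{The cohomological fundamental lemma}

Let $K$ be the derived direct image of $\Ql$ from $\cM$, and $K_d$ that of $\bW$ from $\cH_d$. The characteristic polynomial of $t$ on $\cT$ is $p$. So $K_d$ is supported on $U$, by Proposition~\ref{prop:stalk}, and we regard all these complexes as living on $U$.

\begin{corollary}\label{cor:IC}
$K[\dim U]$ and $K_d[\dim U]$ are perverse, and they are the middle extensions of their restrictions to any dense open subset. Moreover $K_0$ is a local system of rank one on $U$, and $\Frob$ acts trivially on its stalk at $a_0$.
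\end{corollary}
\begin{proof}
The shifted complexes are selfdual, by Theorem~\ref{thm:small}(1), Lemma~\ref{lem:selfdual} and properness. The complexes $K$ and $K_d$ lie in nonnegative degrees. Suppose that one of them has a nonzero stalk at $a$ in degree $i>0$. By Proposition~\ref{prop:stalk}, $a$ satisfies (a) or (b) for some $\delta$ with $2\delta\ge i$. So such points form a set of codimension greater than $i$. Together with selfduality, this characterizes middle extensions \cite[\S2.1]{BBD}.

We have $\cH_0=U'$, and $\cT$ is cyclic there. So every stalk of $K_0$ on $U$ is one dimensional in degree zero. Hence $K_0=j_*\mathcal E$ for a rank one local system $\mathcal E$ on a dense open subset. Since no stalk vanishes, $\mathcal E$ is unramified along every divisor. By purity of the branch locus it extends to $U$. The last assertion is Proposition~\ref{prop:stalk} for $T=\cO/t^{2m}$.
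\end{proof}

Let $\cC\subset\cM\times_U\cM$ be the scheme of pairs $(I',I)$ with $I'$ adjacent to $I$, and put $\cL=(I+I')/I$.

\begin{lemma}\label{lem:hecke}
$\cC$ is a local complete intersection of pure dimension $\dim U$. Its virtual tangent class is $\mathrm{pr}_2^*T_\cM+1-\cL^{-1}$.
\end{lemma}
\begin{proof}
An ideal $I$ defines a selfdual bundle $L\supset\cA[u]$ of rank $2n$ on $\cV$. Let $\cP\to\cM$ classify a point $\tau$ of $\cV$ and an isotropic line $\cL$ in the fibre of $L$ at $\tau$. It is smooth of relative dimension $2n-1$.

Let $L'$ be the modification of $L$ along $(\tau,\cL)$. In the basis $e_\pm$ of \S\ref{sec:RZ} one sees that $L'$ is $u$-stable exactly when $u\cL\subset\cL$, and that $1\in L'$ exactly when $1\in\cL^\perp$. We always have $u\cL\subset\cL^\perp$, because $u$ is skewadjoint. So $\cC\subset\cP$ is the zero scheme of a section of the bundle $\Hom(\cL,\cL^\perp/\cL)\oplus\cL^{-1}$, which has rank $2n-1$.

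By Theorem~\ref{thm:small}(3), $\dim\cM\times_U\cM\le\dim U$, so this section is regular. The formula for the tangent class follows from $T_{\cP/\cM}=1+\Hom(\cL,\cL^\perp/\cL)$.
\end{proof}

Let $\sH=[\cC]_*$ be the resulting endomorphism of $K$.

\begin{theorem}[Cohomological fundamental lemma]\label{thm:coh}
There is an isomorphism of graded Frobenius modules
\[H^*\bigl(\cM(Q(a_0))\bigr)\simeq\bigoplus_{d=0}^NH^*(\cH_{d,a_0},\bW),\]
under which $\sH$ acts on the $d$-th summand by the scalar $N-2d$.
\end{theorem}
\begin{proof}
\emph{Step 1: the generic orthogonal fibre.} Over $U^\circ$ the scheme $\Sigma=\Spec Q'$ is \'etale of degree $N$, the function $S$ is invertible on it, and
\[Q=Q'[u]/(u^2-S)\ \times\ \cO_{U^\circ}[t]/(\alpha^2).\]
The second factor has the single Lagrangian ideal $(\alpha)$. It has no first order deformations, because $(t-\varepsilon)^2=-2\varepsilon t$ modulo $t^2$ and $\varepsilon^2$. A Lagrangian ideal of the first factor is a choice of a square root of $S(x)$ for each $x\in\Sigma$. So $\cM\to U$ is unramified over $U^\circ$, and hence \'etale there, of degree $2^N$. Two points of a fibre are adjacent when they differ at exactly one $x$. The scheme $\cC$ is reduced over $U^\circ$, being of pure dimension and closed in an \'etale cover.

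Let $\varepsilon_x$ be a nonzero odd function on the two square roots of $S(x)$. A stalk of $K|_{U^\circ}$ has the basis $\varepsilon_\Xi=\prod_{x\in\Xi}\varepsilon_x$, indexed by the subsets $\Xi$ of the fibre of $\Sigma$. Changing the root at $x$ changes the sign of $\varepsilon_\Xi$ exactly when $x\in\Xi$. Hence $\sH\varepsilon_\Xi=(N-2|\Xi|)\varepsilon_\Xi$.

By Corollary~\ref{cor:IC}, the decomposition by $d=|\Xi|$ extends to a decomposition $K=\bigoplus_dK^{(d)}$ over $U$, and $\sH$ acts on $K^{(d)}$ by $N-2d$.

\emph{Step 2: the generic linear fibre.} Over $U^\circ$, the scheme $\cH_d$ classifies the subsets $\Xi$ of size $d$, namely the supports of $\Lambda/\cA$. The inclusion $\cA\subset\Lambda$ induces an isomorphism $\cA/S\cA\simeq\Lambda/S\Lambda$. By \eqref{eq:iota}, its determinant differs from $\iota$ by the unit
\[\det(S\mid\Lambda/\cA)=\prod_{x\in\Xi}S(x).\]
So $\bW$ is the pullback of $K_0$, tensored with the Kummer sheaf of this unit. A choice of square roots of the $S(x)$ gives a square root of their product. This identifies the Kummer sheaf with the line spanned by $\varepsilon_\Xi$. Therefore $K_d\simeq K_0\otimes K^{(d)}$ over $U^\circ$.

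\emph{Step 3: specialization.} By Corollary~\ref{cor:IC}, this isomorphism extends over $U$. Now take stalks at $a_0$.
\end{proof}

\section{The trace formula}

\begin{proof}[Proof of Theorems \ref{thm:Lie} and \ref{thm:main}]
Consider $\cC^r\subset\cM^{2r}$, with products taken over $k$, and the regular embedding
\[\Gamma:\cM^r\to\cM^{2r},\qquad(I_0,\dots,I_{r-1})\mapsto(I_0,I_1;\ I_1,I_2;\ \dots;\ I_{r-1},\Fr\,I_0).\]
Their intersection lies over the reduced finite scheme $U(k)$, and its part over $a_0$ is $Z=Z_r(Q(a_0))$. By functoriality of Gysin maps, $\Gamma^![\cC^r]$ is the intersection of the $r$-fold composite of $[\cC]$ with the graph of Frobenius. By \eqref{eq:lefschetz}, its degree on $Z$ is $\Tr(\sH^r\Frob\mid K_{a_0})$.

We compute the same degree by \eqref{eq:fulton}. By Lemma~\ref{lem:hecke}, $\cC^r$ is regularly embedded in the smooth scheme $\cM^{2r}$. By commutativity of Gysin maps \cite[Theorem 6.4]{Fulton}, we may take $Y=\cC^r$ and $X=\cM^r$. On $Z$ we have
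\[N_Y-T_X=(T_{\cM^{2r}}-T_{\cM^r})-T_{\cC^r}=\sum_{i=1}^rT_{\cM,I_i}-\sum_{i=1}^r\bigl(T_{\cM,I_i}+1-\cL_i^{-1}\bigr)=\sum_{i=1}^r(\cL_i^{-1}-1).\]
So the degree is $\Int_r(Q(a_0))$. For $r=0$, the equality $\Int_0=\Tr(\Frob\mid K_{a_0})$ is the Grothendieck trace formula. Theorem~\ref{thm:coh} now gives, for all $r\ge0$,
\[\Int_r(Q(a_0))=\sum_{d=0}^N(N-2d)^r\Tr\bigl(\Frob\mid H^*(\cH_{d,a_0},\bW)\bigr).\]
Comparison with \eqref{eq:Jtrace} proves Theorem~\ref{thm:Lie}, and with it Theorem~\ref{thm:main}.
\end{proof}

\chapter{Proof of the smallness theorem}\label{ch:small}

\section{The two invariant maps}

We treat two representations $Y$ of a group $H$ together. Each has an invariant map $\pi:Y\to\fc$, $\gamma\mapsto(P,\rho)$, and a function $j$.

\paragraph{Linear side.} Here $H=\GL_n$, and $Y$ is the space of triples $\gamma=(C,b,c)$ of a matrix, a column and a row. Put $P=\det(S-C)$, $\rho/P=c(S-C)^{-1}b$ and $j(\gamma)=1$.

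\paragraph{Orthogonal side.} Here $H$ is the orthogonal group of a quadratic space of dimension $2n$ over the residue field, and $Y$ is the space of pairs $\gamma=(C,w)$ with $C$ skewadjoint. Put $P(u^2)=\det(u-C)$, $\rho/P=((S-C^2)^{-1}w,w)$ and $j(\gamma)=\operatorname{Pf}(C)$.

\medskip
The maps $f\mapsto f(C)b$ on $\cA$ and $f\mapsto f(C)w$ on $\cA[u]$ are isomorphisms wherever $P(0)\Res(P,\rho)$ is invertible. The second is isometric for \eqref{eq:form}. So $\pi$ is an $H$-torsor over this open subset of $\fc$. Over a power series ring, the same maps embed $\cA$ in a lattice $\Lambda\subset\rho^{-1}\cA$, and $\cA[u]$ in a selfdual lattice. Thus the points of $\bigsqcup_d\cH_d$ and of $\cM$ over $a$ are the isomorphism classes of integral data $\gamma$ with $\pi(\gamma)=a$.

\begin{lemma}\label{lem:jacobian}
For invariant top forms $dh$, $da$, $d\gamma$ on $H$, $\fc$, $Y$, we have $dh\wedge\pi^*da=j(\gamma)\,d\gamma$ on the torsor, up to a locally constant nonzero scalar.
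\end{lemma}
\begin{proof}
It suffices to check this over $\bar k$ where $C$ is regular semisimple, so we may assume $C$ is diagonal. Let $s_1,\dots,s_n$ be the roots of $P$, and put $\mathsf V=\prod_{i<l}(s_i-s_l)$.

On the linear side, Weyl's integration formula gives $d\gamma/dh=\mathsf V^2\prod_ids_i\,d(b_ic_i)$. Since $\rho/P=\sum_ib_ic_i/(S-s_i)$, each of $P$ and $\rho$ contributes a Jacobian $\mathsf V$. So $da$ is the same form.

On the orthogonal side, let $C$ have eigenvalues $\pm u_i$, and let $b_i,c_i$ be the coordinates of $w$ in a hyperbolic eigenbasis. Then $d\gamma/dh=\mathsf V^2\prod_idu_i\,d(b_ic_i)$ and $\rho/P=\sum_i2b_ic_i/(S-s_i)$. The relation $ds_i=2u_i\,du_i$ produces the Pfaffian.
\end{proof}

\section{Smoothness}

\begin{proof}[Proof of Theorem~\ref{thm:small}(1)]
By properness, it suffices to work at the $\bar k$-points over $a_0$. Put $\breve\cO=\bar k[[t]]$. Such a point is represented by some $\gamma\in Y(\breve\cO)$. These $\gamma$ are translates of one of them by a bounded subset of $H(\bar k((t)))$, and $d\pi_\gamma$ is surjective after inverting $t$. So we can choose $D$ such that, for all of them,
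\begin{equation}\label{eq:D}
t^{D+1}\fc(\breve\cO)\subset t^{2m}\,d\pi_\gamma\bigl(Y(\breve\cO)\bigr).
\end{equation}

Let $R$ be a local Artin $\bar k$-algebra with residue field $\bar k$. A deformation of the point over $R$ is the $H(R[[t]])$-orbit of a lift $\gamma_R\in Y(R[[t]])$ such that $\pi(\gamma_R)$ is a polynomial of degree at most $D$.

Let $R'\to R$ be a small extension with kernel $\mathfrak a$, and choose any lift $\gamma'$ of $\gamma_R$. The terms of degree greater than $D$ in $\pi(\gamma')$ have coefficients in $\mathfrak a$. By \eqref{eq:D}, we can remove them by adding to $\gamma'$ an element of $\mathfrak a\otimes t^{2m}Y(\breve\cO)$. So $\cM$ and $\cH_d$ are smooth.

On the linear side, suppose that we are also given a flat lift of $\cT=\coker C_R$ to $R'$. Lifting a presentation, we may choose $\gamma'$ so that $\coker C'$ is this lift. Since $t^{2m}C^{-1}$ is integral, the correction replaces $C'$ by $C'(1+X)$ with $X\in\mathfrak a\otimes\Mat_n(\breve\cO)$. This does not change the cokernel. Hence $\cH_d\to[\mathfrak{gl}_{2m}/\GL_{2m}]$ is smooth.

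For the dimension, let $\fh$ be the Lie algebra of $H$, and consider the complex
\[\fh(\breve\cO)\longrightarrow Y(\breve\cO)\xrightarrow{\ d\pi_\gamma\ }\fc(\breve\cO).\]
It becomes a short exact sequence after inverting $t$. Let $l_1$ be the length of its middle homology and $l_2$ the length of its cokernel. By \eqref{eq:D}, the tangent space of $\fc_D$ surjects onto the cokernel. So the tangent space at our point has dimension $\dim\fc_D-l_2+l_1$. Now $l_2-l_1$ is the valuation of the determinant of the complex, which is $\val j(\gamma)$ by Lemma~\ref{lem:jacobian}. This equals $0$ on the linear side and $m$ on the orthogonal side.

Finally, if $Q_a$ has a Lagrangian ideal, then its part at each point of $\mathbb A^1$ has even length. So every root of $p$ has even multiplicity. Since $\cM$ is reduced, it maps to $U$.
\end{proof}

\section{The second moment}

Fix a type $(m,N)\ne(0,0)$ and an integer $N'>2m+N$. By Lemma~\ref{lem:finite}, conditions (a) and (b) of Theorem~\ref{thm:small}(3) make sense for jets $a\in\fc(\bar k[t]/t^{N'})$ of this type. They are constructible.

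\begin{proposition}\label{prop:jets}
In the space of all jets, the jets of type $(m,N)$ have the following properties.
\begin{enumerate}[label=(\roman*)]
\item They form a set of codimension at least $m+1$. The codimension is at least $m+2$ unless $(m,N)$ is $(1,0)$ or $(0,1)$.
\item For $\delta\ge1$, those satisfying (a) or (b) form a set of codimension at least $m+2\delta+2$.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) The condition on $P(0)$ has codimension $2m$. If $N\ge1$, there is one more condition on $\rho$ for each $P$. The hypersurface $\Res=0$ is reduced, so $N\ge2$ is a condition of codimension at least $2$. These facts cover all cases.

(ii) We count points over a finite extension $k'$ of $k$, of cardinality $q'$. All implied constants are independent of $k'$. By the Lang--Weil estimates, a constructible set with $O(q'^{\,d})$ points for all $k'$ has dimension at most $d$. Put $\cO'=k'[[t]]$, and give $\fc(\cO')$ and $Y(\cO')$ volume one. The volume of $H(\cO')$ for an integral invariant form is bounded above and below.

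For a cocharacter $\lambda=(\lambda_1,\dots,\lambda_n)$ of $H$, put $|\lambda|=\sum|\lambda_i|$. Let $\langle\lambda\rangle$ be the sum of $\max(\langle\alpha,\lambda\rangle,0)$ over the roots $\alpha$. There are $O(q'^{\langle\lambda\rangle})$ lattices in relative position $\lambda$ to the standard one. For each of them, the data $\gamma$ that are integral for both lattices form a submodule $Y_\lambda\subset Y(\cO')$. The nonzero weights of $Y$ are the roots and the $\pm\lambda_i$, so
\begin{equation}\label{eq:vol}
\vol Y_\lambda=q'^{\,-\langle\lambda\rangle-|\lambda|}.
\end{equation}
Only finitely many $\lambda$ occur for data of type $(m,N)$.

\emph{The orthogonal side.} Let $X_a$ be the set of pairs $I\ne I'$ in $\cM_a$ with $\dim I/(I\cap I')$ even. This dimension is $|\lambda|$, so $|\lambda|\ge2$. The selfdual lattice attached to $I$ has one of two isometry types over $\cO'$, and we sum over both. We have $|j(\gamma)|=q'^{\,-m}$. Integrating over the torsor by Lemma~\ref{lem:jacobian} gives
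\[\int\#X_a(k')\,da\ \ll\ q'^{\,-m}\sum_{|\lambda|\ge2}q'^{\langle\lambda\rangle}\vol Y_\lambda\ \ll\ q'^{\,-m-2},\]
where $a$ runs over the data of type $(m,N)$. So the total space of the $X_a$ has dimension at most $2nN'-m-2$.

If $\cM_a$ has an irreducible component of dimension at least $\delta\ge1$, then $X_a$ contains all pairs of distinct points of that component. So $\dim X_a\ge2\delta$, which proves the bound for (a).

\emph{The linear side.} Fix an even $\cO'$-module $T$ of length $2m$, and put $\nu=\nu(T)$. We claim that, for $\gamma=(C,b,c)$ uniformly distributed in $Y_\lambda$,
\begin{equation}\label{eq:prob}
\operatorname{Prob}(\coker C\simeq T)\ll q'^{\,-2m-2\nu}.
\end{equation}
In a suitably ordered basis $e_1,\dots,e_n$, the columns of $C$ are independent, and the $i$-th column is uniform on a submodule containing $e_1,\dots,e_i$. For a surjection $\phi:\cO'^{\,n}\to T$, let $T_i$ be the span of $\phi(e_1),\dots,\phi(e_i)$. Then $\phi C=0$ with probability at most $\prod_i|T_i|^{-1}$. At most $\prod_i|T_i|$ surjections give the same chain $(T_i)$.

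So the expected number of surjections $\coker C\to T$ is at most the number of chains $T_1\subset\dots\subset T_n=T$ of submodules. Every chain refines to a composition series, and $T$ has $O(q'^{\,2\nu})$ composition series \cite[II.4]{Macdonald}. On the other hand $|\Aut T|\gg q'^{\,2m+4\nu}$ \cite[II.1]{Macdonald}. Dividing gives \eqref{eq:prob}.

Let $\cH_a^T$ be the locus $\cT\simeq T$ in $\cH_{d,a}$. Two distinct lattices in it have the same volume, so their relative position satisfies $|\lambda|\ge2$. By Lemma~\ref{lem:jacobian}, \eqref{eq:vol} and \eqref{eq:prob},
\[\int\#\cH_a^T(k')\,da\ll q'^{\,-2m-2\nu},\qquad\int\#\{\Lambda\ne\Lambda'\in\cH_a^T(k')\}\,da\ll q'^{\,-2m-2\nu-2}.\]
Consider the jets with $\dim\cH_a^T=\delta'$, where $\delta'+\nu\ge\delta$. If $\delta'\ge1$, the second bound gives codimension at least $2\delta'+2m+2\nu+2$. If $\delta'=0$, then $\nu\ge1$, and so $m\ge2$. The first bound then gives codimension at least $2m+2\nu\ge m+2+2\delta$.
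\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}(2) and (3)]
Return to the family, with $N'=2m+N+1$, and take $D\ge N'^2$. For $a\in U(\bar k)$, let $x_1,\dots,x_l$ be the distinct roots of $ph$, so that $l<N'$. The expansion of $a$ at $x_i$ is a Lie datum of some type $(m_i,N_i)\ne(0,0)$, and $\sum m_i=m$. The fibres $\cM_a$ and $\bigsqcup_d\cH_{d,a}$ are the products of the corresponding local fibres, and $\nu$ is additive.

For distinct $x_1,\dots,x_l$, the affine linear map from $\fc_D$ to the product of the spaces of $N'$-jets at the $x_i$ is surjective. Therefore conditions of codimension $c_i$ on these jets, with the $x_i$ allowed to move, define a subset of $U'$ of codimension at least $\sum_i(c_i-1)$.

By Proposition~\ref{prop:jets}(i) we always have $c_i-1\ge m_i$. If $a\notin U^\circ$, one of these inequalities is strict. So $U\smallsetminus U^\circ$ has codimension at least $m+1$ in $U'$, which proves (2).

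If $a$ satisfies (a) or (b), then its local data satisfy the same condition for integers $\delta_i\ge0$ with $\sum\delta_i\ge\delta$. Whenever $\delta_i\ge1$, Proposition~\ref{prop:jets}(ii) gives $c_i-1\ge m_i+2\delta_i+1$. So the codimension in $U'$ is at least $m+2\delta+1$. Since $U$ has codimension $m$, this proves (3).
\end{proof}

\appendix
\chapter{Technical lemmas}\label{app}

\section{The determinant cover}\label{sec:cover}

\begin{proof}[Proof of Proposition~\ref{prop:weight}]
We may assume that $\val\det C$ is even.

\emph{Two covers.} Let $(\Lambda|\Lambda')$ be the relative determinant line of \cite{ADK}, equal to $\det(\Lambda/\Lambda')$ when $\Lambda'\subset\Lambda$. Let $\widehat G$ be the group of pairs $(h,\theta)$, where $h\in\GL_n(F)$ and $\theta$ is a basis of $(\cO^n|h\cO^n)$ modulo $k^{\times2}$. The product is $(h,\theta)(h',\theta')=(hh',\theta\wedge h\theta')$. This double cover is canonically split over $\GL_n(\cO)$.

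Let $G^{\rm ev}$ be the set of integral matrices with even cokernel. For $X\in G^{\rm ev}$, let $\bs_1(X)\in\widetilde\GL_n(F)$ be the lift at which $\cB$ is positive. Put $\bs_2(X)=(X,o(\cO^n/X\cO^n))\in\widehat G$. Both sections are equivariant under $\GL_n(\cO)$ on each side. When $X$ and $X^h$ lie in $G^{\rm ev}$, define signs $\epsilon_1,\epsilon_2$ by
\[h^{-1}\bs_1(X)h=(\det X,\det h)\,\epsilon_1\,\bs_1(X^h),\qquad h^{-1}\bs_2(X)h=\epsilon_2\,\bs_2(X^h).\]

By the cocycle identity for $\epsilon$ \cite[Lemma 2.2.1]{MW}, we may assume $h_0=1$. Then $\bs(C)=\bs_1(C)$ by \cite[Lemma B.1.4]{MW}. If $\Lambda/C\Lambda$ is not even, both sides of the proposition vanish. Otherwise take $X=C$ above. The left side is $\epsilon_1q^{\nu(\Lambda/C\Lambda)}$. By \eqref{eq:iota} and the product law in $\widehat G$, the right side is $\epsilon_2q^{\nu(\Lambda/C\Lambda)}$. It remains to prove that $\epsilon_1=\epsilon_2$.

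\emph{Their sum is pulled back by the determinant.} For diagonal matrices $a$ and $b$, the commutators in the two covers are
\[(\det a,\det b)\prod_i(a_i,b_i)\qquad\text{and}\qquad\eta(-1)^{\val\det a\,\val\det b}\prod_i(a_i,b_i).\]
The first follows from $\sigma(a,b)=\prod_{i<l}(a_i,b_l)$. By bimultiplicativity, it suffices to check the second when each matrix has a single entry different from $1$, equal to a unit or to $t$. That case is immediate from the product law.

Let $G'$ be the Baer sum of the two covers. Its commutator is trivial on the diagonal torus of $\SL_n$. Both covers are compatible with increasing $n$, and $K_2(F)$ is generated by commutators of diagonal matrices \cite[\S\S5, 8, 9]{Milnor}. Hence $G'$ splits over $\SL_n(F)$. The splitting is unique, so its image is normal. Let $\phi:G'\to E$ be the quotient by it. Then $E$ is a double cover of $F^\times$ with commutator $\eta(-1)^{\val a\,\val b}(a,b)$.

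\emph{Conclusion.} Let $\bs_3$ be the section of $G'$ over $G^{\rm ev}$ given by $\bs_1$ and $\bs_2$. We claim that $\phi(\bs_3(X))$ depends only on $\det X$.

On $\GL_n(\cO)$, the map $\phi\bs_3$ is a homomorphism. It kills $\SL_n(\cO)$, which is generated by elementary matrices of odd order. On the matrices $\diag(t^{2\mu_i})$ with $\mu_i\ge0$ we have $\bs_1=\bs$, and both $\bs_1$ and $\bs_2$ are multiplicative \cite[(C3)--(C5)]{MW}. The images of these matrices in $E$ are central. The $n$ generators $\diag(1,\dots,t^2,\dots,1)$ are conjugate under $\GL_n(\cO)$, so they have the same image. The claim now follows from the Cartan decomposition.

Apply $\phi$ to the identity $h^{-1}\bs_3(X)h=(\det X,\det h)\,\epsilon_1\epsilon_2\,\bs_3(X^h)$. Since $\val\det X$ is even, the left side becomes $(\det X,\det h)\,\phi(\bs_3(X))$. Hence $\epsilon_1\epsilon_2=1$.
\end{proof}

\section{The stalks of the metaplectic complex}\label{sec:stalk}

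\begin{proof}[Proof of Proposition~\ref{prop:stalk}]
Write $G(T)=R\Gamma_c(\Gr_m(T),\cK)$ and $\{i\}=[-2i](-i)$. We use two standard facts. The compactly supported cohomology of $\cK$ vanishes on a variety with a $\mathbb G_m$-action for which $\Phi$ has odd weight. In particular, it vanishes on an affine space on which $\Phi$ is a nonconstant affine linear function.

\emph{Step 1: odd blocks.} If $T$ has a Jordan block of odd size, scale that block. This commutes with $t$ and gives $\Phi$ odd weight. So $G(T)=0$.

\emph{Step 2: disjoint spectra.} Let $T=T_1\oplus T_2$, where the $T_i$ have dimension $2m_i$ and no common eigenvalue. For $\xi\in\Hom(T_2,T_1)$, the operator $t+\xi$ is conjugate to $t$ by a unipotent matrix depending algebraically on $\xi$. So the Kummer sheaf of $t+\xi$ on $\Gr_m(T)\times\Hom(T_2,T_1)$ has cohomology $G(T)\{4m_1m_2\}$.

We compute this again by first fixing $X\in\Gr_m(T)$. Let $X_1=X\cap T_1$, and let $X_2$ be the image of $X$ in $T_2$. The map $t+\xi:X\to T/X$ is block triangular, with diagonal blocks $t:X_i\to T_i/X_i$. As $\xi$ varies, the corner block $X_2\to T_1/X_1$ takes all values. There are three cases.
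\begin{itemize}
\item If $\dim X_1>m_1$, the first block has a kernel, so $\Phi=0$.
\item If $\dim X_1<m_1$, the first block has a zero row in a suitable basis. Scaling that row of the corner block gives $\Phi$ weight one, so the fibre has no cohomology.
\item If $\dim X_1=m_1$, then $\Phi=\Phi_1\Phi_2$ up to a constant. These $X$ form an affine bundle of rank $m_1m_2$ over $\Gr_{m_1}(T_1)\times\Gr_{m_2}(T_2)$.
\end{itemize}
Hence $G(T)\simeq G(T_1)\otimes G(T_2)\{m_1m_2\}$ over $\bar k$. The normalized stalks are therefore multiplicative. Adding a scalar to $t$ does not change $\Phi$, so we may assume that $t$ is nilpotent.

\emph{Step 3: fixing a vector.} Let $T=\bigoplus(\cO/t^{2\mu_i})e_i$ with $\mu_1\ge\mu_2\ge\cdots$. We work over $k$, and we may take $\theta=o(T)$. Let $\psi$ be the coefficient of $e_1$ in the basis $t^le_i$. Its kernel is $t$-stable, so $\Phi(X)\ne0$ forces $\psi|_X\ne0$.

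The pairs $(X,v)$ with $v\in X$ and $\psi(v)=1$ form an affine bundle of rank $m-1$ over the locus $\psi|_X\ne0$. For each such $v$, the $\cO$-linear automorphism that sends $e_1$ to $v$ and fixes the other $e_i$ has determinant $1$. So the variety of pairs is also $\mathbb A^{2m-1}\times\{X\ni e_1\}$, compatibly with $\cK$. Writing $G(T,v)=R\Gamma_c(\{X\ni v\},\cK)$, we obtain
\begin{equation}\label{eq:step3}
G(T)\simeq G(T,e_1)\{m\}.
\end{equation}

\emph{Step 4: shortening a block.} This step does not need $\mu_1$ to be maximal. Put $e'=t^2e_1$ and $T'=\cO e'\oplus\bigoplus_{i>1}\cO e_i$. Suppose that $e_1\in X$ and $\Phi(X)\ne0$. Then $te_1\notin X$, so
\[X=ke_1\oplus\{v+\xi(v)\,te_1:\ v\in X'\}\]
for a unique $X'\in\Gr_{m-1}(T')$ and a unique linear form $\xi$ on $X'$. With $\theta'=o(T')$, the value $\Phi(X)$ equals the value of $\Phi$ at $X'$ for the map $t+e'\otimes\xi$.

This value is an affine linear function of $\xi$. If $e'\in X'$, it is the constant $\Phi(X')$. If $e'\notin X'$, it is either zero or nonconstant. Hence
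\begin{equation}\label{eq:step4}
G(T,e_1)\simeq G(T',e')\{m-1\}.
\end{equation}

After $\mu_1$ applications of \eqref{eq:step4}, the first block has disappeared and the marked vector is $0$. We then apply \eqref{eq:step3} to the remaining blocks and continue. In the end $G(T)\simeq\Ql\{w\}$, with
\[w=\sum_{l=0}^{m-1}l+\sum_i(\mu_i+\mu_{i+1}+\cdots)=\frac{m(m+1)}2+\nu(T).\]
Changing $\theta$ by a scalar multiplies $\Frob$ by the value of $\eta$ on that scalar. This proves the proposition.
\end{proof}

\backmatter
\begin{thebibliography}{99}
\bibitem{ADK} E. Arbarello, C. De Concini and V. Kac, \emph{The infinite wedge representation and the reciprocity law for algebraic curves}, Proc. Sympos. Pure Math. 49, Part 1 (1989).
\bibitem{BBD} A. Beilinson, J. Bernstein and P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).
\bibitem{BFN} A. Braverman, M. Finkelberg and H. Nakajima, \emph{Towards a mathematical definition of Coulomb branches of $3$-dimensional $\mathcal N=4$ gauge theories, II}, Adv. Theor. Math. Phys. 22 (2018).
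\bibitem{FL} M. Finkelberg and S. Lysenko, \emph{Twisted geometric Satake equivalence}, J. Inst. Math. Jussieu 9 (2010).
\bibitem{Fulton} W. Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.
\bibitem{GGP} W. T. Gan, B. Gross and D. Prasad, \emph{Symplectic local root numbers, central critical $L$-values, and restriction problems in the representation theory of classical groups}, Ast\'erisque 346 (2012).
\bibitem{GP} B. Gross and D. Prasad, \emph{On the decomposition of a representation of $\SO_n$ when restricted to $\SO_{n-1}$}, Canad. J. Math. 44 (1992).
\bibitem{HLZ} X. He, C. Li and Y. Zhu, \emph{Fine Deligne--Lusztig varieties and arithmetic fundamental lemmas}, arXiv:1901.02870.
\bibitem{KM} E. Kaplan and J. M\"ollers, \emph{A Godement--Jacquet type integral and the metaplectic Shalika model}, arXiv:1603.01671.
\bibitem{LZ} C. Li and Y. Zhu, \emph{Arithmetic intersection on GSpin Rapoport--Zink spaces}, Compos. Math. 154 (2018).
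\bibitem{LH} S. D. Li-Huerta, \emph{Local-global compatibility over function fields}, arXiv:2301.09711.
\bibitem{LW} S. Liu and Z. Wang, \emph{Higher period integrals and derivatives of $L$-functions}, arXiv:2504.00275.
\bibitem{Lusztig} G. Lusztig, \emph{Intersection cohomology complexes on a reductive group}, Invent. Math. 75 (1984).
\bibitem{Macdonald} I. G. Macdonald, \emph{Symmetric functions and Hall polynomials}, 2nd ed., Oxford, 1995.
\bibitem{MW} Z. Mao and C. Wan, \emph{A relative trace formula for the orthogonal Gan--Gross--Prasad model and the proof of its fundamental lemma}, arXiv:2611.12724.
\bibitem{MZ} A. Mihatsch and W. Zhang, \emph{On the arithmetic fundamental lemma conjecture over a general $p$-adic field}, J. Eur. Math. Soc. 26 (2024).
\bibitem{Milnor} J. Milnor, \emph{Introduction to algebraic $K$-theory}, Ann. of Math. Stud. 72, 1971.
\bibitem{Siebert} B. Siebert, \emph{Virtual fundamental classes, global normal cones and Fulton's canonical classes}, in Frobenius manifolds, Vieweg, 2004.
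\bibitem{Wang} Z. Wang, \emph{Special cycle on shtukas and categorical trace}, arXiv:2509.05526.
\bibitem{Yun} Z. Yun, \emph{The fundamental lemma of Jacquet and Rallis}, with an appendix by J. Gordon, Duke Math. J. 156 (2011).
\bibitem{YunICM} Z. Yun, \emph{Hitchin type moduli stacks in automorphic representation theory}, Proc. ICM 2018, arXiv:1809.01811.
\bibitem{YZ} Z. Yun and W. Zhang, \emph{Shtukas and the Taylor expansion of $L$-functions}, Ann. of Math. 186 (2017).
\bibitem{Z12} W. Zhang, \emph{On arithmetic fundamental lemmas}, Invent. Math. 188 (2012).
\bibitem{Z21} W. Zhang, \emph{Weil representation and arithmetic fundamental lemma}, Ann. of Math. 193 (2021).
\end{thebibliography}

\end{document}
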